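\documentclass[12pt, a4paper]{amsart}

\usepackage{fullpage, amsmath, amsfonts, amsthm, amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcL}{\mathcal{L}}

\begin{document}

\title{Non-realizability results for spaces of orderings and Witt rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a space of orderings, and abstract Witt rings of every level,
that do not come from a field, not even up to elementary equivalence.
We deduce that an inverse limit of absolute Galois groups need not be an absolute Galois group.
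\end{abstract}

\section{Introduction}

The Witt ring of a field is determined by the group of square classes together with the value sets of binary quadratic forms,
and its reduced version is determined by the signs that elements take at the orderings of the field.
Much of the theory of quadratic forms uses only a few formal properties of these data.
In the 1970s this led Marshall to the notions of a space of orderings and of an abstract Witt ring \cite{Ma80,Ma96},
which were later recast in first-order terms as special groups \cite{DM}.
With any such axiomatization comes the question of whether something has been left out.
This is the {\em realization problem}:
Is every space of orderings the space of orderings of a field,
and is every abstract Witt ring the Witt ring of a field?
See \cite{Ma02,Ma04} for surveys.

The answer is positive for several classes.
Craven \cite{Cr75} realized all spaces of orderings of stability index at most one.
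Finite spaces are realizable by Marshall's classification \cite{Ma79} and the constructions of Br\"ocker \cite{Br} and Craven \cite{Cr78},
and Witt rings of elementary type are realizable by work of Kula \cite{Kula}.
Astier and Mariano \cite{AM} realized all inverse limits of finite reduced special groups.
In the search for a counterexample, G\l{}adki and Marshall \cite{GlM} studied quotients of spaces of orderings.
Closest in spirit to our work is that of Gondard-Cozette and Marshall \cite{GoM},
who investigated which features of the continuous map from orderings to real places can be recovered in an abstract space.
To our knowledge both forms of the problem have remained open.

In this note we show that both have a negative answer, and that the gap between the axioms and fields is visible in first-order logic:

\begin{Theorem}\label{thm:orderings}
There is a countable space of orderings of stability index two
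which is not isomorphic to the space of orderings of any field, or of any preordered field.
Moreover, some first-order sentence is true in the spaces of orderings of all preordered fields and false in this one.
\end{Theorem}

\begin{Theorem}\label{thm:witt}
For every $s\in\{1,2,4,8,\dots,\infty\}$ there is a countable abstract Witt ring of level $s$
which is not isomorphic to the Witt ring of any field.
Moreover, some first-order sentence is true for the Witt rings of all fields and false for this one.
\end{Theorem}

Here sentences speak about square classes and value sets, see Section \ref{sec:statement}.
By the results just quoted, neither the cardinality nor the stability index in Theorem \ref{thm:orderings} can be lowered.
Our examples are infinite, and they say nothing about finitely generated Witt rings.
The example of level one has a consequence in Galois theory:

\begin{Corollary}\label{cor:galois}
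There is a sequence $\Lambda_0\leftarrow\Lambda_1\leftarrow\cdots$ of split epimorphisms
between finitely generated absolute Galois groups of cohomological dimension at most two
whose inverse limit is not an absolute Galois group.
\end{Corollary}

Thus absolute Galois groups cannot be characterized by conditions that are preserved under such limits.

The method has a parallel in the work of Anscombe, Dittmann and Fehm \cite{ADF} on fields that are dense in their real and $p$-adic closures.
They control a condition on all orderings or valuations of a field at once
by combining the compactness of the space of these with an approximation theorem.
After naming a holomorphy domain by a predicate, they show that the condition is elementary.
In \cite[Section 7]{ADF} they also use a sequence of valuations whose effect appears only in the limit.
We need none of their theorems, and we study a different condition,
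namely that a quadratic character comes from a valuation.
A finite piece of an abstract structure can force a character to come from a valuation in every realization,
by the theory of rigid elements \cite{Ware,AEJ}.
By compactness, the same then holds for limits of such characters.
By approximation, three such limits with trivial product must come from one common valuation.
This imposes a restriction on value sets, which the abstract axioms do not impose.

\section{Statement of general result}
\label{sec:statement}

A {\bf character} of a group is a homomorphism to $\{\pm1\}$.
Sets of characters carry the topology of pointwise convergence.

By a {\bf scheme} we mean a multiplicative group $G$ with $a^2=1$ for all $a\in G$,
together with a distinguished element $-1$ (possibly equal to $1$)
and, for each $a\in G$, a subset $D(a)\subseteq G$ containing $1$ and $a$.
One should think of $D(a)$ as the value set of the form $\langle1,a\rangle$.
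We write $-a=(-1)a$, and we define products of schemes componentwise.
Schemes are structures in the language $\mcL$ consisting of multiplication, the constants $1$ and $-1$, and the binary relation $b\in D(a)$.

A {\bf realization} of a scheme $G$ is a field $F$ with a surjective homomorphism $\pi\colon F^\times\to G$
such that $\pi(-1)=-1$ and
\begin{equation}\label{eq:real}
 D(\pi(\alpha))=\big\{\pi(t+t'\alpha) : t,t'\in\ker\pi\cup\{0\},\ (t,t')\neq(0,0)\big\}
\end{equation}
for all $\alpha\in F^\times$ with $\pi(\alpha)\neq-1$.
Note that $t+t'\alpha\neq0$ here.
If a realization exists, $G$ is {\bf realizable}.
We put no restriction on the characteristic of $F$ or on the kernel of $\pi$.

\begin{Example}\label{ex:fields}
(1) The scheme of the Witt ring of a field $F$ of characteristic not two is $F^\times/F^{\times2}$,
where $D(a)$ consists of the classes of the non-zero values of $\langle 1,a\rangle$.
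It is realized by the quotient map.

(2) Let $T$ be a proper preordering of $F$, for instance the set of sums of squares in a formally real field.
The space of orderings of $(F,T)$ is the set $X_T$ of orderings containing $T$,
together with the group $G_T=F^\times/T^\times$ of sign functions on $X_T$.
In its scheme, $b\in D(a)$ means that $b$ is positive wherever $a$ is.
If $-\alpha\notin T$, then $T+\alpha T$ is a proper preordering, hence the intersection of the orderings containing it.
So this scheme is also realized by the quotient map.
\end{Example}

We call a character $\chi$ of a scheme $G$ {\bf rigid} if $\chi(-1)=1$ and there is a subgroup $N\subseteq\ker\chi$ such that
\begin{enumerate}
\item[(R1)] $D(a)\subseteq N\cup aN$ for every $a\in G$ with $\chi(a)=-1$, and
\item[(R2)] $D(b)\not\subseteq N\cup bN$ for some $b\in\ker\chi$ with $-b\notin N$.
\end{enumerate}
We call $G$ {\bf obstructed} if the closure of the set of rigid characters contains $\chi_1,\chi_2,\chi_3$ such that
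\begin{enumerate}
\item[(O1)] $\chi_1\chi_2\chi_3=1$, and
\item[(O2)] there are $a\in G$ and $c\in D(a)$ with $\chi_1(a)=-1$, $\chi_2(a)=1$ and $\chi_2(c)=-1$.
\end{enumerate}

\begin{Lemma}\label{lem:product}
If $G$ is obstructed, then so is $G\times G'$, for every scheme $G'$.
\end{Lemma}

\begin{proof}
Compose all characters with the projection to $G$, replace each $N$ by $N\times G'$,
and replace each of the elements $g\in G$ witnessing (R2) and (O2) by $(g,1)$.
\end{proof}

On the side of fields, a character of $F^\times$ is {\bf valuative}
if it is trivial on $\mcO^\times$ for some valuation ring $\mcO$ of $F$.
The following two statements connect these notions.

\begin{Proposition}\label{prop:rigid}
If $\pi\colon F^\times\to G$ is a realization and $\chi$ is a rigid character of $G$, then $\chi\circ\pi$ is valuative.
\end{Proposition}

\begin{Proposition}\label{prop:limit}
Let $F$ be a field.
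\begin{enumerate}
\item The set of valuative characters of $F^\times$ is closed.
\item If $\chi_1,\chi_2,\chi_3$ are valuative and $\chi_1\chi_2\chi_3=1$,
then there is one valuation ring $\mcO$ of $F$ such that all three are trivial on $\mcO^\times$.
\end{enumerate}
\end{Proposition}

\begin{Corollary}\label{cor:obstructed}
An obstructed scheme is not realizable.
\end{Corollary}

\begin{proof}
Let $\chi_1,\chi_2,\chi_3,a,c$ be as in the definition, and suppose that $\pi\colon F^\times\to G$ is a realization.
The characters $\chi_i\circ\pi$ are valuative by Propositions \ref{prop:rigid} and \ref{prop:limit}(1).
By Proposition \ref{prop:limit}(2), they are all trivial on the units of a single valuation $v$.

As $\chi_1$ is a limit of rigid characters we have $\chi_1(-1)=1$, so $a\neq-1$.
Write $a=\pi(\alpha)$ and, using \eqref{eq:real}, $c=\pi(t+t'\alpha)$.
Since $c\notin\{1,a\}$, both $t$ and $t'$ are non-zero.
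The character $\chi_1\circ\pi$ takes different values at $t$ and $t'\alpha$, so $v(t)\neq v(t'\alpha)$.
Therefore $t+t'\alpha$ is the product of a unit with either $t$ or $t'\alpha$.
In both cases $\chi_2(c)=1$, contradicting (O2).
\end{proof}

The general result is that this obstruction cannot be removed by passing to an elementarily equivalent scheme:

\begin{Proposition}\label{prop:sentence}
For every obstructed scheme $G$ there is an $\mcL$-sentence that is true in all realizable schemes and false in $G$.
\end{Proposition}

Propositions \ref{prop:rigid}, \ref{prop:limit} and \ref{prop:sentence} are proved in
Sections \ref{sec:rigid}, \ref{sec:limit} and \ref{sec:elementary}, respectively.
Section \ref{sec:examples} contains the construction of obstructed schemes and the proofs of the two theorems.
Corollary \ref{cor:galois} is deduced in Section \ref{sec:galois}.

\section{Valuations from rigid characters}
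\label{sec:rigid}

The following lemma is a case of the theorem of Ware \cite{Ware} and Arason--Elman--Jacob \cite[Theorem 2.16]{AEJ}.
Their general statement allows $H$ to be enlarged in an exceptional case.
Since it matters for us that this does not happen, we include a proof along their lines.

\begin{Lemma}\label{lem:AEJ}
Let $F$ be a field and let $F^{\times2}\subseteq T\subseteq H\subseteq F^\times$ be subgroups with $-1\in H$. Suppose that
\begin{enumerate}
\item $1+x\in T\cup xT$ for all $x\in F^\times\setminus H$, and
\item there is $b\in H$ with $-b\notin T$ and $1+b\notin T\cup bT$.
\end{enumerate}
Then $\mcO^\times\subseteq H$ for some valuation ring $\mcO$ of $F$.
\end{Lemma}

\begin{proof}
We may assume that $H\neq F^\times$. Let
$$
 M=\{x\in F^\times\setminus H : 1+x\in T\}.
$$
For $x\in F^\times\setminus H$, assumption (1) shows that $T+xT\subseteq T\cup xT$,
and that exactly one of $x$ and $x^{-1}$ lies in $M$.
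For $x,y\in M$ we have $1-xy=(1+x)-x(1+y)$, and hence
\begin{equation}\label{eq:coset}
 1-xy\in T\cup(-x)T.
\end{equation}
By symmetry also $1-xy\in T\cup(-y)T$. In particular, $1-xy\in T$ whenever $xT\neq yT$.

{\em Step 1: $1-xy\in T$ for all $x,y\in M$.}
The elements $-b/x$ and $-1/(bx)$ lie outside $H$, in the coset $-bxT$, which is different from $xT$.
If $-b/x\in M$, then by what we just saw $1+b\in T$.
If $-1/(bx)\in M$, then likewise $1+b^{-1}\in T$, that is, $1+b\in bT$.
Both are excluded by (2), so the inverses $-x/b$ and $-bx$ belong to $M$.
The same applies to $y$.
Now use \eqref{eq:coset} for the pair $x,y$ and for the pair $-bx,-y/b$, which has the same product.
We get that $1-xy$ lies in both $T\cup(-x)T$ and $T\cup bxT$, hence in $T$.

Taking $y=x$ in Step 1 shows that $1-x\in T$ for $x\in M$, so $M=-M$.
From $1-y/(1+y)=1/(1+y)$ we then see that $y/(1+y)\in M$ for all $y\in M$.

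{\em Step 2: The set $\mcO=\{a\in F: 1+aM\subseteq T\}$ is closed under multiplication.}
Clearly $0,1\in\mcO$ and $\mcO=-\mcO$.
An element $a\in H$ lies in $\mcO$ if and only if $aM\subseteq M$, and so $(\mcO\cap H)\cdot\mcO\subseteq\mcO$.
An element $a\in F^\times\setminus H$ lies in $\mcO$ if and only if $a\in M$:
One direction is Step 1, and if $a\notin M$, then $-a^{-1}\in M$, so that $0\in1+aM$.
For $a\in\mcO$ and $y\in M$ we have
$$
 1+(1+a)y=(1+y)\Big(1+a\cdot\frac{y}{1+y}\Big)\in T.
$$
Thus $1+\mcO\subseteq\mcO$, and in particular $1+M\subseteq\mcO\cap H$.

It remains to show that $xy\in\mcO$ for $x,y\in M$.
The element $w=(1+y)\cdot x/(1+x)$ lies in $(\mcO\cap H)\cdot M\subseteq M$.
Therefore $1-xy=(1+x)(1-w)\in\mcO$, and so $xy=1-(1-xy)\in\mcO$.

{\em Step 3: $\mcO$ is a valuation ring.}
Let $a\in F\setminus\mcO$.
If $a\notin H$, then $a^{-1}\in M\subseteq\mcO$.
If $a\in H$, there is $x\in M$ with $ax\notin M$.
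Then $(ax)^{-1}\in M$, and $a^{-1}=x\cdot(ax)^{-1}\in\mcO$ by Step 2.
Given non-zero $a,a'\in\mcO$, we may therefore assume that $a'/a\in\mcO$, and then $a+a'=a(1+a'/a)\in\mcO$.

Finally, an element of $F^\times\setminus H$ and its inverse cannot both lie in $M$, so $\mcO^\times\subseteq H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $N$ and $b$ be as in (R1) and (R2).
We verify the hypotheses of Lemma \ref{lem:AEJ} for $T=\pi^{-1}(N)$ and $H=\ker(\chi\circ\pi)$.
Certainly $F^{\times 2}\subseteq T\subseteq H$ and $-1\in H$.
If $x\in F^\times\setminus H$, then $\pi(x)\neq-1$, so $\pi(1+x)\in D(\pi(x))$ by \eqref{eq:real},
and $1+x\in T\cup xT$ by (R1).

For the second hypothesis, choose $c\in D(b)\setminus(N\cup bN)$.
As $b\neq-1$, we can write $b=\pi(\beta)$ and $c=\pi(t+t'\beta)$ as in \eqref{eq:real},
and $t,t'\neq0$ because $c\notin\{1,b\}$.
Then $\beta'=t'\beta/t$ satisfies $\pi(\beta')=b$ and $\pi(1+\beta')=c$.
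Hence $\beta'\in H$, $-\beta'\notin T$ and $1+\beta'\notin T\cup\beta'T$.
\end{proof}

\section{Limits and approximation}
\label{sec:limit}

The first part of Proposition \ref{prop:limit} expresses the compactness of the space of valuations.
Its Galois-theoretic counterpart is Pop's theorem that inertia elements form a closed set \cite{Pop}.

\begin{proof}[Proof of Proposition \ref{prop:limit}(1)]
Let $\chi$ be in the closure of the set of valuative characters.
For each finite $E\subseteq F^\times$ choose a valuation ring $\mcO_E$
and a character $\chi_E$ that is trivial on $\mcO_E^\times$ and agrees with $\chi$ on $E$.
Let $\mcU$ be an ultrafilter on the set of all such $E$ which contains $\{E:x\in E\}$ for every $x\in F^\times$.
The ultraproduct of the $\mcO_E$ is a valuation ring of the ultrapower $F^\mcU$.
Its intersection $\mcO$ with $F$ is a valuation ring of $F$.
If $x\in\mcO^\times$, then for $\mcU$-almost all $E$ we have both $x\in E$ and $x\in\mcO_E^\times$,
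so $\chi(x)=\chi_E(x)=1$.
\end{proof}

For valuation rings $\mcO,\mcO'$ of $F$ we write $\mcO\mcO'$ for their finest common coarsening.
We quote Ribenboim's approximation theorem \cite{Rib}.
A version for compact sets of valuations plays the corresponding role in \cite[Proposition 4.4]{ADF}.

\begin{Proposition}\label{prop:approx}
Let $\mcO_1,\dots,\mcO_n$ be pairwise incomparable valuation rings of $F$,
and let $z_1,\dots,z_n\in F^\times$ satisfy $z_i/z_j\in(\mcO_i\mcO_j)^\times$ for all $i,j$.
Then there is $z\in F^\times$ with $z/z_i\in\mcO_i^\times$ for all $i$.
\end{Proposition}

Comparability arguments like the next one are familiar from the theory of commuting pairs in Galois groups, see for example \cite{Topaz}.

\begin{proof}[Proof of Proposition \ref{prop:limit}(2)]
Choose valuation rings $\mcO_i$ such that $\chi_i$ is trivial on $\mcO_i^\times$.
It suffices to find a valuation ring on whose units two of the characters are trivial.
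If two of the $\mcO_i$ are comparable, the smaller one will do, so assume that they are pairwise incomparable.

The coarsenings of $\mcO_3$ form a chain.
After exchanging the indices $1$ and $2$ if necessary, we have $\mcO_1\mcO_3\subseteq\mcO_2\mcO_3$.
Let $u\in\mcO_1^\times$.
Then $u$ is a unit in both $\mcO_1\mcO_3$ and $\mcO_2\mcO_3$,
so Proposition \ref{prop:approx} applies to $(z_1,z_2,z_3)=(1,1,u)$.
It gives $z\in\mcO_1^\times\cap\mcO_2^\times$ with $z/u\in\mcO_3^\times$, and therefore
$$
 \chi_3(u)=\chi_3(z)=\chi_1(z)\chi_2(z)=1.
$$
Thus $\chi_1$ and $\chi_3$ are both trivial on $\mcO_1^\times$.
\end{proof}

\section{Passing to elementarily equivalent schemes}
\label{sec:elementary}

The definition of an obstructed scheme quantifies over characters and subgroups, so it is not given by an $\mcL$-sentence.
It is enough for our purposes that it survives in ultrapowers.

\begin{Lemma}\label{lem:ultra}
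Every ultrapower of an obstructed scheme is obstructed.
\end{Lemma}

\begin{proof}
Let $\mcU$ be an ultrafilter on a set $J$, and let $\chi_1,\chi_2,\chi_3$ witness that $G$ is obstructed.
They induce characters $\chi_i^\mcU$ of $G^\mcU$ which satisfy (O1) and (O2).
We have to show that each $\chi_i^\mcU$ is a limit of rigid characters.

Let $g^1,\dots,g^r\in G^\mcU$, with representatives $(g^k_j)_{j\in J}$.
For each $j$ choose a rigid character $\eta_j$ of $G$ that agrees with $\chi_i$ on $g_j^1,\dots,g_j^r$,
and a subgroup $N_j\subseteq\ker\eta_j$ satisfying (R1) and (R2).
The ultraproduct of the $\eta_j$ is a character of $G^\mcU$ that agrees with $\chi_i^\mcU$ on $g^1,\dots,g^r$.
By \L{}o\'s's theorem it is rigid, with the ultraproduct of the $N_j$ as the required subgroup.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sentence}]
Realizations $(F,G',\pi)$ form an elementary class of two-sorted structures,
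since $\pi$, and with it its kernel, is part of the language.
Suppose that there is no sentence as claimed.
Then every sentence true in $G$ is true in some realizable scheme,
so by the compactness theorem there is a realization $(F,G',\pi)$ with $G'\equiv G$.
By the Keisler--Shelah theorem \cite{Shelah} there is an ultrafilter $\mcU$ with $G^\mcU\cong(G')^\mcU$.
This scheme is realized by $F^\mcU$, and it is obstructed by Lemma \ref{lem:ultra}.
This contradicts Corollary \ref{cor:obstructed}.
\end{proof}

\begin{Remark}
For the scheme of a preordering, keeping $\ker\pi$ in the language is essential.
The sums of squares of $F^\mcU$ form the ultrapower of those of $F$ when the Pythagoras number of $F$ is finite, but not in general.
This is the reason for the predicate in \cite[Section 2]{ADF},
and it is why we work with arbitrary preorderings throughout.
\end{Remark}

\section{Spaces of orderings and Witt rings}
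\label{sec:examples}

Both examples come from one construction. Let $I=\{1,2,3\}$.
Suppose we are given finite schemes $G_0$ and $\Gamma$, a character $\tau$ of $\Gamma$,
and homomorphisms $\psi_i\colon G_0\to\Gamma$ for $i\in I$, such that the following hold:
\begin{enumerate}
\item[(C1)] $\psi_i(-1)=-1$ and $\psi_i(D(a))\subseteq D(\psi_i(a))$ for all $a\in G_0$ and $i\in I$.
\item[(C2)] $\tau(-1)=1$, and $D(a)=\{1,a\}$ for all $a\in\Gamma$ with $\tau(a)=-1$,
but $D(b)\neq\{1,b\}$ for some $b\in\ker\tau$ with $b\neq-1$.
\item[(C3)] The characters $\chi_i=\tau\circ\psi_i$ of $G_0$ satisfy (O1) and (O2).
\end{enumerate}
Inside the product $G_0\times\Gamma^{I\times\mathbb{N}}$, consider the countable subgroup
\begin{equation}\label{eq:G}
 G=\big\{(g_0,(g_{i,n})) : g_{i,n}=\psi_i(g_0)\text{ for all but finitely many }(i,n)\big\}.
\end{equation}
It is a scheme, where $c\in D(a)$ means that this relation holds in every component.
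We write $\iota\colon G_0\to G$ for the map $g\mapsto(g,(\psi_i(g))_{i,n})$.
We write $\iota_{i,n}\colon\Gamma\to G$ for the map that puts its argument in the component $(i,n)$ and $1$ in all the others.
These maps are homomorphisms and preserve the relation $c\in D(a)$.

\begin{Lemma}\label{lem:construction}
The scheme $G$ is obstructed.
\end{Lemma}

\begin{proof}
Let $\tau_{i,n}$ be the character $g\mapsto\tau(g_{i,n})$, and let $N=\{g\in G:g_{i,n}=1\}$.
By (C2) we have $\tau_{i,n}(-1)=1$ and (R1).
If $b$ is as in (C2) and $c\in D(b)\setminus\{1,b\}$,
then $\iota_{i,n}(b)$ and $\iota_{i,n}(c)$ show that (R2) holds.
So $\tau_{i,n}$ is rigid.

For each $g\in G$ we have $\tau_{i,n}(g)=\chi_i(g_0)$ for all large $n$.
Hence the three characters $g\mapsto\chi_i(g_0)$ are limits of rigid characters.
They satisfy (O1) by (C3), and applying $\iota$ to the witnesses of (O2) in $G_0$ gives witnesses in $G$.
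\end{proof}

We turn to orderings.
For a set $X$, a subgroup $G\subseteq\{\pm1\}^X$ and $a,b\in G$, put
$$
 D(a,b)=\big\{c\in G: c(x)\in\{a(x),b(x)\}\text{ for all }x\in X\big\}.
$$
Following \cite[Chapter 2]{Ma96}, the pair $(X,G)$ is a {\bf space of orderings} if it satisfies these axioms:
\begin{enumerate}
\item[(AX1)] $X\neq\emptyset$, and $G$ contains the constant function $-1$ and separates the points of $X$.
\item[(AX2)] If a character $x$ of $G$ satisfies $x(-1)=-1$ and $D(a,b)\subseteq\ker x$ for all $a,b\in\ker x$,
then $x$ is the evaluation at a point of $X$.
\item[(AX3)] If $b\in D(a_1,c)$ and $c\in D(a_2,a_3)$, then $b\in D(d,a_3)$ for some $d\in D(a_1,a_2)$.
\end{enumerate}
The pairs $(X_T,G_T)$ of Example \ref{ex:fields}(2) satisfy them.
The scheme of a space of orderings is $G$ with $D(a)=D(1,a)$.
Its {\bf stability index} is the least $k$ such that every set $\{x\in X: g_1(x)=\dots=g_r(x)=1\}$, with $g_j\in G$,
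can be described by $k$ conditions of this kind.

\begin{proof}[Proof of Theorem \ref{thm:orderings}]
Let $G_0=\{\pm1\}^I$. Let $Y=I\times\{+,-\}$, and let $\Gamma$ be the group of those $f\colon Y\to\{\pm1\}$ for which
$$
 \tau(f):=f(l,+)f(l,-)
$$
does not depend on $l\in I$.
If $K$ is a totally real cubic number field, then $(I,G_0)$ is the space of orderings of $K$,
and by the Baer--Krull theorem $(Y,\Gamma)$ is that of $K((t))$.
In particular both satisfy the axioms.
For $i\in I$ write $I\setminus\{i\}=\{j,k\}$ with $j<k$, and define $\psi_i\colon G_0\to\Gamma$ by
$$
 \psi_i(g)(l,+)=g(j),\qquad\psi_i(g)(l,-)=g(k)\qquad(l\in I).
$$

We check the hypotheses of the construction.
As $\psi_i$ is the pullback along a map $Y\to I$, it preserves $-1$ and the relation $c\in D(a,b)$.
This gives (C1).

Clearly $\tau(-1)=1$.
If $\tau(a)=-1$, then $a$ takes the value $1$ at exactly one point of each pair $\{(l,+),(l,-)\}$.
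Any $c\in D(a)$ equals $1$ at these three points and $\tau(c)$ at the other three, so $c\in\{1,a\}$.
If $b$ is $1$ on the first pair and $-1$ on the other two, then $\tau(b)=1$, $b\neq-1$, and $D(b)$ has four elements.
This gives (C2).

Finally $\chi_1(g)=g(2)g(3)$, $\chi_2(g)=g(1)g(3)$ and $\chi_3(g)=g(1)g(2)$.
So (O1) holds, and $a=(-1,1,-1)$ and $c=(-1,1,1)$ satisfy (O2). This gives (C3).

Let $G$ be as in \eqref{eq:G}. We regard it as a group of functions on the countable set
$$
 X=I\sqcup\bigsqcup_{(i,n)\in I\times\mathbb{N}}Y_{i,n},
$$
where each {\em block} $Y_{i,n}$ is a copy of $Y$.
We claim that $(X,G)$ is a space of orderings. Axiom (AX1) is clear.

For (AX2), let $x$ be a character satisfying the hypothesis, and let $e_{i,n}=\iota_{i,n}(-1)$.
Suppose first that $x(e_{i,n})=-1$ for some $(i,n)$.
Then $\ker x$ contains $-e_{i,n}$, and hence $D(1,-e_{i,n})=\{g\in G:g_{i,n}=1\}$.
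So $x(g)=x'(g_{i,n})$, where $x'=x\circ\iota_{i,n}$.
Since $\iota_{i,n}$ preserves the relation $c\in D(a,b)$, the character $x'$ satisfies the hypothesis of (AX2) for $\Gamma$.
Thus $x$ is the evaluation at a point of $Y_{i,n}$.
Suppose now that $x(e_{i,n})=1$ for all $(i,n)$.
Then $\ker x$ contains all the groups $D(1,e_{i,n})=\iota_{i,n}(\Gamma)$, and these generate $\{g\in G:g_0=1\}$.
So $x(g)=x'(g_0)$, where $x'=x\circ\iota$.
As before, $x'$ satisfies the hypothesis of (AX2) for $G_0$, and $x$ is the evaluation at a point of $I$.

For (AX3), let $a_1,a_2,a_3,b,c\in G$ be given.
Choose $d_0\in G_0$ by applying (AX3) in $G_0$ to their components $g_0$.
For all but finitely many $(i,n)$, each of the five elements satisfies $g_{i,n}=\psi_i(g_0)$,
and there $d_{i,n}=\psi_i(d_0)$ has the required properties.
On the remaining blocks choose $d_{i,n}$ by (AX3) in $\Gamma$.
The resulting $d$ lies in $G$. This proves the claim.

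Next we determine the stability index.
In $(I,G_0)$, and for elements of $\ker\tau$ in $(Y,\Gamma)$, any number of conditions $g_j=1$ can be replaced by one.
In $(Y,\Gamma)$, one condition $g_j=1$ with $\tau(g_j)=-1$ leaves one point of each pair,
and every subset of these three points is cut out by one further element of $\ker\tau$.
Patching as for (AX3), we see that two conditions suffice in $(X,G)$.
One does not suffice, since no $f\in\Gamma$ takes the value $1$ at exactly one point of $Y$.

The scheme of $(X,G)$ is obstructed by Lemma \ref{lem:construction}.
The theorem now follows from Proposition \ref{prop:sentence} and Example \ref{ex:fields}(2).
\end{proof}

\begin{Remark}
The space $X$ consists of three points and of isolated points that accumulate at them.
In a field, the two orderings in each pair of a block would have the same real place.
In the limit the three points of $I$ would then share a real place as well,
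so that by Baer--Krull the product of their sign characters would be a fourth ordering.
In $X$ it is not.
\end{Remark}

\begin{Remark}
The scheme $G$ is the union of a chain of substructures isomorphic to $G_0\times\Gamma^{3m}$.
These belong to finite spaces of orderings and are therefore realizable.
So the sentence in Theorem \ref{thm:orderings} cannot be chosen $\forall\exists$,
and the theorem of \cite{AM} fails for direct limits in place of inverse limits.
\end{Remark}

To treat finite levels we use the description of abstract Witt rings in \cite{MY}, see also \cite{Ma80}.
Let $G$ be a group with $a^2=1$ for all $a$ and with a distinguished element $-1$, and let $B$ be an abelian group.
A {\bf linked quaternionic mapping} is a symmetric bimultiplicative map $q\colon G\times G\to B$
such that $q(a,-a)=1$ for all $a$ and
\begin{enumerate}
\item[(L)] if $q(a,b)=q(c,d)$, then $q(a,x)=q(c,x)=q(a,b)$ for some $x\in G$.
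\end{enumerate}
Such a map defines an abstract Witt ring, whose scheme is $G$ with $D(a)=\{b:q(-a,b)=1\}$.
The {\bf level} is the least $n$ for which the form $n\times\langle1\rangle$ represents $-1$, or $\infty$ if there is none.

\begin{proof}[Proof of Theorem \ref{thm:witt}]
The Witt ring of a space of orderings is an abstract Witt ring of infinite level with the same scheme \cite{Ma80}.
So the case $s=\infty$ is settled by the previous example.

Now let $s=1$. In this part of the proof all distinguished elements are equal to $1$.
Let $U$ be the Klein four-group and $\chi_1,\chi_2,\chi_3$ its non-trivial characters.
Let $G_0=U$, with $D(a)=U$ for all $a$.
Let $\Gamma=U\times\{1,t\}$, let $\tau$ be the character with kernel $U$, and define $q_\Gamma\colon\Gamma\times\Gamma\to U$ by
$$
 q_\Gamma(ut^\alpha,u't^\beta)=u^\beta(u')^\alpha\qquad(u,u'\in U,\ \alpha,\beta\in\{0,1\}).
$$
This map is symmetric and bimultiplicative, and $q_\Gamma(a,a)=1$.
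To verify (L), let $w=q_\Gamma(a,b)=q_\Gamma(c,d)$.
If $w=1$, take $x=1$.
Otherwise each of $a$ and $c$ either lies outside $U$ or equals $w$.
If both lie outside $U$, take $x=w$.
If both equal $w$, take $x=t$.
If one is $w$ and the other is $ut$, take $x=uwt$.

In the scheme of $q_\Gamma$ we have $D(ut)=\{1,ut\}$ for $u\in U$, and $D(u)=U$ for $1\neq u\in U$. So (C2) holds.
Define $\psi_i(g)=1$ if $\chi_i(g)=1$, and $\psi_i(g)=t$ otherwise.
Then $\tau\circ\psi_i=\chi_i$, and (C1) holds because $q_\Gamma$ is trivial on $\{1,t\}\times\{1,t\}$.
Condition (C3) holds because $\chi_1$ and $\chi_2$ are independent and $D(a)=U$ in $G_0$.

Let $G$ be as in \eqref{eq:G}, and define
\begin{equation}\label{eq:q}
 q\colon G\times G\to U^{I\times\mathbb{N}},\qquad q(a,b)=\big(q_\Gamma(a_{i,n},b_{i,n})\big)_{i,n}.
\end{equation}
This is a linked quaternionic mapping.
Indeed, in the situation of (L), the common value is $1$ in all but finitely many components.
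We may take $x_0=1$ and $x_{i,n}=1$ in those components, and use (L) for $q_\Gamma$ in the others.
The scheme of $q$ is $G$, which is obstructed by Lemma \ref{lem:construction}. Its level is $1$.

For a general power $s$ of two, there is a countable field $k$ of characteristic zero and level $s$,
by a theorem of Pfister \cite[Chapter XI]{Lam}.
The componentwise product of $q$ with the quaternion algebra map of $k$ is a linked quaternionic mapping.
It has level $s$, because value sets in a product are formed componentwise.
Its scheme is obstructed by Lemma \ref{lem:product}.

In each case we conclude by Proposition \ref{prop:sentence} and Example \ref{ex:fields}(1).
\end{proof}

\section{Inverse limits of absolute Galois groups}
\label{sec:galois}

We use two facts about absolute Galois groups.
First, every free profinite group is the absolute Galois group of some extension of $\mathbb{C}$,
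by the theorem of Lubotzky and van den Dries \cite[Corollary 23.1.2]{FJ}.
Second, a free profinite product of finitely many absolute Galois groups is an absolute Galois group.
This is due to Ershov, Mel'nikov and, in general, Koenigsmann, see \cite{Koe}.
All cohomology below has coefficients in $\mathbb{Z}/2$.

\begin{proof}[Proof of Corollary \ref{cor:galois}]
Let $\Phi$ be the free profinite group on $\sigma_1,\sigma_2$, and put $\sigma_3=\sigma_1\sigma_2$.
Let $\Delta=\Phi\times\hat{\mathbb{Z}}$.
If $\Phi$ is the absolute Galois group of $k\supseteq\mathbb{C}$, then $\Delta$ is that of $k((t))$.
Let $\Lambda_m$ be the free profinite product of $\Lambda_0=\Phi$ and of copies $\Delta_{i,n}$ of $\Delta$,
for $i\in I$ and $1\leq n\leq m$.
It is a finitely generated absolute Galois group.
In positive degrees, the cohomology of a free product is the direct sum of that of the factors.
In particular $\Lambda_m$ has cohomological dimension at most two.

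Define $\Lambda_{m+1}\to\Lambda_m$ to be the identity on $\Lambda_m$.
On $\Delta_{i,m+1}$, let it be trivial on the factor $\Phi$ and send $1\in\hat{\mathbb{Z}}$ to $\sigma_i\in\Lambda_0$.
This is a split epimorphism. Let $\Lambda$ be the inverse limit.

We compare the cohomology of $\Lambda$ with the example of level one from Section \ref{sec:examples}.
Identify $H^1(\Phi)$ with $U$, so that $\chi_i$ is the evaluation at $\sigma_i$.
We have $H^2(\Phi)=H^2(\hat{\mathbb{Z}})=0$.
By the K\"unneth formula, $H^1(\Delta)=\Gamma$ and $H^2(\Delta)=U$, and the cup product is $q_\Gamma$.
Hence $H^1(\Lambda_m)=G_0\times\Gamma^{3m}$, with componentwise cup product.
The inflation map $H^1(\Lambda_m)\to H^1(\Lambda_{m+1})$ appends the three components $\psi_i(g_0)$.
The inflation maps on $H^2$ are injective, since the epimorphisms split.
Passing to the limit, we obtain $H^1(\Lambda)=G$,
and $a\cup b=0$ if and only if $q(a,b)=1$, with $q$ as in \eqref{eq:q}.

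Suppose that $\Lambda$ is the absolute Galois group of a field $F$.
Since $H^2(\Lambda)\neq0$, the characteristic of $F$ is not two.
Kummer theory identifies $F^\times/F^{\times2}$ with $G$. Let $\varepsilon\in G$ be the class of $-1\in F$.
For every $a\in G$ we have $a\cup\varepsilon=a\cup a=0$.
The pairing $q_\Gamma$ is non-degenerate, so taking $a\in\iota_{i,n}(\Gamma)$ shows that $\varepsilon_{i,n}=1$ for all $(i,n)$.
Then $\psi_i(\varepsilon_0)=1$ for all $i$, and so $\varepsilon=1$.
It follows that the form $\langle1,a\rangle$ represents $b$ over $F$ if and only if $a\cup b=0$,
that is, if and only if $b\in D(a)$.
Thus $F$ realizes $G$, which contradicts Corollary \ref{cor:obstructed}.
\end{proof}

\end{document}
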